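\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\schubert}{\mathfrak{S}}
\newcommand{\key}{\kappa}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\comp}[1]{\mathbf{#1}}
\newcommand{\ii}{\sqrt{-1}}

\begin{document}

\title[Approximating Schubert structure constants]{Approximating Schubert structure constants \\ of the general linear group}
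\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14N15; Secondary 05E14, 14G40, 68W20}

\keywords{Schubert polynomials, Littlewood--Richardson coefficients, Demazure characters, approximate counting, arithmetic Hodge index theorem}

\begin{abstract}
  The Schubert structure constants extend the Littlewood--Richardson coefficients to products of arbitrary Schubert polynomials. No combinatorial rule is known for them, and computing them exactly is $\#\mathsf{P}$-hard. We give a randomized polynomial time algorithm that approximates any of these constants to within an arbitrarily small fraction of the largest adjacent coefficient in the same product. In particular, it has arbitrarily small relative error on every coefficient within a polynomial factor of the largest one. The algorithm is a random walk on trees of galleries of flags, and we deduce its convergence from the arithmetic Hodge index theorem.
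\end{abstract}

\maketitle
\tableofcontents

%
\section{Introduction}
%
\label{sec:introduction}

The multiplication of Schubert classes is the basic problem of intersection theory on the flag variety. The Schubert polynomials of Lascoux and Sch{\"u}tzenberger \cite{LS82} make it a problem about polynomials. A product of two of them expands into Schubert polynomials with nonnegative integer coefficients, the \emph{Schubert structure constants}, which count the flags lying in three general Schubert varieties. For Grassmannian permutations these are the Littlewood--Richardson coefficients. Combinatorial rules are known when one factor is a Schur polynomial with one cell \cite{Mon59}, one row \cite{Sot96} or two rows \cite{Yu26}, and under various restrictions on descents \cite{Hua23,KZ17}, but there is none in general.

Assaf and Quijada \cite{AQ19} proved a signed Pieri rule for the Demazure characters of the general linear group, or \emph{key polynomials}, and suggested a full product rule for key polynomials as an approach to the Schubert structure constants. Hodges \cite{Hod26} has since disproved the main positivity conjecture for such products. Moreover, Hodges and Yin \cite{HY26} showed that computing Schubert structure constants is $\#\mathsf{P}$-hard, so even a positive rule is not expected to evaluate them efficiently. On the other hand, Pak and Robichaux \cite{PR25} decide in randomized polynomial time whether a given constant is zero. Between these two results lies the question of how large a nonzero constant is.

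We prove, in Theorem~\ref{thm:main}, that any coefficient in any product of Schubert polynomials can be approximated in randomized polynomial time, with error at most $\varepsilon$ times the largest \emph{adjacent} coefficient in that product. Here two permutations are adjacent if they differ by a simple transposition on the left and a transposition on the right. For Littlewood--Richardson coefficients, this means moving one cell of the partition. Nothing is assumed about the factors or their number. The error is at most $\varepsilon$ times the coefficient itself whenever no adjacent coefficient is superpolynomially larger. This holds for the largest term of every product, and for terms carrying almost all of the sum of its coefficients. To our knowledge, this is the first polynomial time approximation of this kind for general Schubert structure constants, and it is new even for Littlewood--Richardson coefficients.

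Our proof passes through the volumes of Bott--Samelson varieties whose galleries are allowed to branch. These volumes govern the growth of the polynomials obtained by alternately multiplying Demazure characters and applying Demazure operators. Theorem~\ref{thm:volume} approximates them, and in Section~\ref{sec:volumes} we reduce Theorem~\ref{thm:main} to it. The volumes are estimated by a random walk, and the difficulty is to show that the walk has no bottleneck, since no convex body or combinatorial model is available. In Section~\ref{sec:transport}, we regard the variety as a scheme over the integers and use the arithmetic Hodge index theorem \cite{Mor96,YZ17} to bound the cost of moving between two measures on it by its height. In Section~\ref{sec:sampling}, we turn this bound into an algorithm.

The closest model for our result is the algorithm of Jerrum and Sinclair \cite{JS89} for the permanent, whose running time is polynomial in the ratio of near-perfect to perfect matchings. Narayanan \cite{Nar14} approximates Littlewood--Richardson coefficients deep inside their cone by volumes of polytopes. For general Schubert structure constants, the randomized counting theorem of \cite{HY26} together with \cite{Sto85} gives approximations using an $\mathsf{NP}$ oracle. Hodge theory was used to bound mixing times of discrete walks by Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV19}. The perturbation of a metric in our proof comes from the equidistribution theorem of Szpiro, Ullmo and Zhang \cite{SUZ97}, and Favre and Rivera-Letelier \cite{FRL06} bound differences of measures on the projective line by a height times a Dirichlet energy. What we add is the use of such a bound, in high dimension, to prove that an algorithm converges.

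Two things are not achieved here. We give no combinatorial rule, and we give no relative approximation of a coefficient that is exponentially smaller than an adjacent one. In Section~\ref{sec:applications}, we specialize the theorem to typical terms, Schur polynomials and vexillary key polynomials, and we exhibit a coefficient to which the second limitation applies.

%
\section{Gallery combinatorics}
%
\label{sec:galleries}

Schubert varieties are resolved by galleries, which are sequences of flags that change one subspace at a time. In Section~\ref{sec:galleries-schubert}, we collect the facts we need about Schubert polynomials. In Section~\ref{sec:galleries-trees}, we let galleries branch and define the associated volume. In Section~\ref{sec:galleries-gram}, we write this volume as the average of a determinant.

\subsection{Schubert polynomials}
\label{sec:galleries-schubert}

Fix $n \geq 2$ and set $N = \binom{n}{2}$. We write $s_i$ for the simple transpositions, $t_{p,q}$ for the transposition of $p<q$, and $w_0$ for the longest element of $S_n$. The Schubert polynomials $\schubert_w$ for $w \in S_\infty$ form a basis of $\mathbb{Z}[x_1,x_2,\ldots]$. Those for which $w$ has no descent beyond $n-1$ form a basis of $\mathbb{Z}[x_1,\ldots,x_{n-1}]$. See \cite{Mac91,Man01} for these and the other standard facts in this section.

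Let $\Fl$ be the variety of complete flags $F = (F_1 \subset \cdots \subset F_n)$ in $\mathbb{C}^n$, and identify $x_a$ with $-c_1(F_a/F_{a-1})$. The $\schubert_y$ for $y \in S_n$ give a basis of $H^*(\Fl)$. For $f \in \mathbb{Z}[x_1,\ldots,x_n]$ and $y \in S_n$, the coefficient $[\schubert_y] f$ equals $\int_{\Fl} f\, \schubert_{w_0 y}$. For $\lambda \in \mathbb{Z}^n$, we write $\lambda(F)$ for the class $\sum_a \lambda_a x_a$. Let $\varpi_i = (1^i,0^{n-i})$ and $\rho = \varpi_1 + \cdots + \varpi_{n-1}$. The classes $\varpi_i(F)$ are nef, $\int_{\Fl} \rho(F)^N = N!$, and Monk's rule \cite{Mon59} gives
\begin{equation}
  \rho(F) \cdot \schubert_y = \sum_{\substack{p<q\leq n \\ \ell(y t_{p,q}) = \ell(y)+1}} (q-p)\, \schubert_{y t_{p,q}} \qquad \text{in } H^*(\Fl).
  \label{e:monk}
\end{equation}

A \emph{gallery} with word $i_1 \cdots i_k$ is a sequence of $k+1$ flags in which the $j$th step may change only the subspace of dimension $i_j$. If the word is reduced for $y$, then the galleries starting at a flag $E$ map birationally, by their last flag, onto the Schubert variety $X_y(E)$, whose class is $\schubert_{w_0 y}$. If the word is not reduced, then the image has dimension less than $k$. Reversing galleries shows that $F \in X_y(E)$ if and only if $E \in X_{y^{-1}}(F)$.

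We also use the following formula of Hamaker, Pechenik, Speyer and Weigandt.

\begin{proposition}[\cite{HPSW20}]
  For every $u \in S_\infty$, we have
  \[ \sum_{a} \frac{\partial}{\partial x_a} \schubert_u = \sum_{\ell(s_i u) < \ell(u)} i\, \schubert_{s_i u} . \]
  \label{prop:derivative}
\end{proposition}

Given $u_1,\ldots,u_m \in S_n$, define nonnegative integers $c(w)$ by
\begin{equation}
  \schubert_{u_1} \cdots \schubert_{u_m} = \sum_{w \in S_\infty} c(w)\, \schubert_w .
  \label{e:product}
\end{equation}
For $m=2$, these are the Schubert structure constants $c_{u_1,u_2}^{w}$.

\begin{definition}
  Permutations $w$ and $w'$ are \emph{adjacent} if $w' = s_i w t_{p,q}$ for some $i$ and some $p<q$. We write $c^*(w)$ for the largest value of $c(w')$ with $w'$ adjacent to $w$.
  \label{def:adjacent}
\end{definition}

Adjacency is symmetric. Since $w^{-1} s_i w$ is a transposition, every permutation is adjacent to itself, and so $c(w) \leq c^*(w)$.

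\begin{example}
  We have $\schubert_{1324}^2 = (x_1+x_2)^2 = \schubert_{2314} + \schubert_{1423}$. These two terms are adjacent, since $1423 = s_3 \cdot 2314 \cdot t_{1,3}$.
\end{example}

\subsection{Gallery trees}
\label{sec:galleries-trees}

\begin{definition}
  A \emph{gallery tree} of size $D \geq 1$ has vertices $0,1,\ldots,D$ and root $0$. Each vertex $r \geq 1$ has a parent $\bar{r} < r$ and a letter $i_r \in \{1,\ldots,n-1\}$. Its \emph{gallery variety} $X$ consists of the tuples of flags $(F^0,\ldots,F^D)$ such that $F^0$ is the standard flag and $F^r$ agrees with $F^{\bar{r}}$ in every dimension other than $i_r$.
  \label{def:tree}
\end{definition}

Choosing the flags in order exhibits $X$ as a tower of $\mathbb{P}^1$-bundles. Thus $X$ is a smooth projective scheme over $\mathbb{Z}$ of relative dimension $D$. Let $V_r$ be the subspace of dimension $i_r$ in $F^r$. The Pl{\"u}cker vectors of $V_1,\ldots,V_D$ embed $X$ in a product of projective spaces. Let $\overline{L}_r$ be the pullback of $\mathcal{O}(1)$ from the $r$th factor with its Fubini--Study metric, and let $\omega_r$ be its first Chern form, which has class $\varpi_{i_r}(F^r)$.

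\begin{definition}
  The \emph{volume} of a gallery tree with \emph{weights} $\comp{b} \in \mathbb{Z}_{\geq 0}^D$ is
  \begin{equation}
    \Vol(\comp{b}) = \frac{1}{D!} \int_X \omega^D , \qquad \text{where } \omega = b_1 \omega_1 + \cdots + b_D \omega_D .
    \label{e:volume}
  \end{equation}
\end{definition}

\begin{remark}
  Let $\pi_i$ be the Demazure operators. Working inward from the leaves, set $\chi_r = \pi_{i_r}\big(x^{b_r \varpi_{i_r}} \prod_{\bar{s} = r} \chi_s\big)$, and let $\chi_{\comp{b}} = \prod_{\bar{s}=0} \chi_s$. By \cite{Dem74}, the value of $\chi_{\comp{b}}$ at $(1,\ldots,1)$ is the Euler characteristic of $\bigotimes_r L_r^{b_r}$. Hence $\Vol(\comp{b})$ is the coefficient of $k^D$ in $\chi_{k\comp{b}}(1,\ldots,1)$. Every key polynomial arises from a path, and each branch point introduces a product.
  \label{rem:demazure}
\end{remark}

\subsection{Gram matrices}
\label{sec:galleries-gram}

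We use the compact parametrization of Bott--Samelson varieties; see \cite{GK94}. Let $\K = \SU(2)^D$, with the $r$th factor acting on coordinates $i_r$ and $i_r+1$ of $\mathbb{C}^n$. Give $\K$ its Haar probability measure $dg$ and the product metric in which each factor is the unit $3$-sphere. Thus the length of an element of $\mathfrak{su}(2)$ is its operator norm. For $g \in \K$, set
\[ k_0 = 1, \qquad k_r = k_{\bar{r}}\, g_r, \qquad F^r = k_r F^0 . \]
This defines a surjection from $\K$ to $X$. A function on $\K$ is \emph{invariant} if it factors through $X$.

Give matrices the Frobenius norm, and let $f_i$ be the matrix unit in position $(i+1,i)$. For a strictly lower triangular matrix $A$, let $A^{(i)}$ be the result of setting its entry in that position to zero, and let $\Pi_i A$ retain only the entries $(a,a')$ with $a' \leq i < a$.

\begin{definition}
  For $g \in \K$, define linear maps $A_r$ from $\mathbb{C}^D$ to strictly lower triangular matrices by $A_0 = 0$ and
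  \begin{equation}
    A_r \xi = g_r^{-1} (A_{\bar{r}}\, \xi)^{(i_r)} g_r + \xi_r f_{i_r} .
    \label{e:recursion}
  \end{equation}
  The \emph{Gram matrix} for the weights $\comp{b}$ is the Hermitian matrix $G = G_{\comp{b}}(g)$ with
  \[ \xi^* G\, \xi = \sum_{r=1}^D b_r \| \Pi_{i_r} A_r \xi \|^2 . \]
  For $0 \leq j \leq D$, let $\Delta_j(g)$ be the principal minor of $G$ on the indices greater than $j$, so that $\Delta_0 = \det G$ and $\Delta_D = 1$.
  \label{def:gram}
\end{definition}

Conjugation by $g_r$ preserves the space of strictly lower triangular matrices that vanish in position $(i_r+1,i_r)$. The two terms in Eq.~\eqref{e:recursion} are therefore orthogonal, and induction gives
\begin{equation}
  \|A_r \xi\| \leq \|\xi\| .
  \label{e:contraction}
\end{equation}

Let $\Theta_r$ be the strictly lower triangular part of $k_r^{-1} dk_r$, and let $\theta_r$ be its entry in position $(i_r+1,i_r)$.

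\begin{lemma}
  The forms $\theta = (\theta_1,\ldots,\theta_D)$ at $g$ give complex linear coordinates on the tangent space of $X$ at the image of $g$, and $\Theta_r = A_r \theta$. Moreover, every $\xi \in \mathbb{C}^D$ is the value of $\theta$ on a tangent vector to $\K$ of length at most $2\sqrt{D}\,\|\xi\|$.
  \label{lem:coframe}
\end{lemma}

\begin{proof}
  Identify the tangent space of $\Fl$ at $k_r F^0$ with the strictly lower triangular matrices by means of $k_r$. Then $\Theta_r$ is the differential of the holomorphic map $X \rightarrow \Fl$ given by $F^r$. We have
  \[ k_r^{-1} dk_r = g_r^{-1} (k_{\bar{r}}^{-1} dk_{\bar{r}}) g_r + g_r^{-1} dg_r , \]
  and the last term is supported in the $2 \times 2$ block of $g_r$. Hence $\Theta_r = A_r \theta$ by induction. Since the flags $F^r$ embed $X$, the complex linear map $\theta$ is injective on the tangent space, and so it is an isomorphism.

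  Given $\xi$, let $\beta_r$ be the entry of $A_{\bar{r}}\, \xi$ in position $(i+1,i)$, where $i = i_r$. Take the tangent vector with
  \[ g_r^{-1} dg_r = (\xi_r f_i - \overline{\xi}_r f_i^*) - g_r^{-1} (\beta_r f_i - \overline{\beta}_r f_i^*) g_r \ \in\ \mathfrak{su}(2). \]
  By induction, $k_r^{-1} dk_r = A_r \xi - (A_r \xi)^*$ on this vector, so $\theta = \xi$. By Eq.~\eqref{e:contraction}, each of its $D$ components has length at most $|\xi_r| + |\beta_r| \leq 2\|\xi\|$.
\end{proof}

\begin{lemma}
  The functions $\Delta_j$ are invariant. As measures on $X$, the forms $\omega^D$ and $\omega_1 \wedge \omega^{D-1}$ are the images of $D!\, \Delta_0\, dg$ and $(D-1)!\, \Delta_1\, dg$, respectively. In particular, $\Vol(\comp{b}) = \int_{\K} \det G_{\comp{b}}\, dg$.
  \label{lem:density}
\end{lemma}

\begin{proof}
  The form $\omega_r$ is $\frac{\ii}{2\pi} \sum z \wedge \overline{z}$, summed over the entries $z$ of $\Pi_{i_r} \Theta_r$. Thus $G$ is the matrix of $\omega$ in the coordinates $\theta$, and $\omega_1 = \frac{\ii}{2\pi} \theta_1 \wedge \overline{\theta}_1$. Changing $g$ without changing its image multiplies each $k_r$ on the right by a diagonal unitary matrix. This multiplies each $\theta_r$ by a phase, which preserves the principal minors of $G$. Finally, on a fiber of the $r$th step of the tower, $\frac{\ii}{2\pi} \theta_r \wedge \overline{\theta}_r$ is the rotation invariant probability measure on $\mathbb{P}^1$. By induction along the tower, the product of these $D$ forms is the image of $dg$.
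\end{proof}

\begin{example}
  Take $n=3$ and the path with letters $1,2$. If $g_2$ has first column $(y,z)$, then $G$ is diagonal with entries $b_1 + b_2 |z|^2$ and $b_2$. The average of $|z|^2$ is $\frac{1}{2}$, so $\Vol(\comp{b}) = b_1 b_2 + \frac{1}{2} b_2^2$. For $\comp{b} = (1,1)$, this agrees with Remark~\ref{rem:demazure}, since $\chi_{k\comp{b}} = \key_{(0,2k,k)}$ has $\frac{3}{2}k^2 + \frac{5}{2}k + 1$ monomials, counted with multiplicity.
\end{example}

When all weights are positive, these determinants are well conditioned.

\begin{lemma}
  Suppose $1 \leq b_r \leq R$ for all $r$. Then
  \begin{enumerate}
  \item the eigenvalues of $G$ lie in $[1,DR]$;
  \item $1 \leq \Delta_j / \Delta_{j+1} \leq DR$ for $0 \leq j < D$;
  \item if every component of $h \in \K$ is within distance $\delta = 1/(4D^3R)$ of the identity, then $e^{-1} \leq \Delta_j(gh)/\Delta_j(g) \leq e$.
  \end{enumerate}
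  \label{lem:bounds}
\end{lemma}

\begin{proof}
  The matrix $\Pi_{i_r} A_r \xi$ has $\xi_r$ as an entry and has norm at most $\|\xi\|$, which gives (1). The ratio in (2) is the reciprocal of a diagonal entry of the inverse of a principal submatrix of $G$, so (2) follows from (1).

  For (3), move one component $g_s$ at unit speed. It enters $A_r$ through at most one conjugation, which is preceded and followed by maps of norm at most $1$. Hence the derivative of $A_r$ has norm at most $2$, and the derivative $\dot{G}$ of $G$ has norm at most $4DR$. The derivative of $\log \Delta_j$ is the trace of the inverse of a principal submatrix of $G$ times the corresponding submatrix of $\dot{G}$. By (1), it is at most $4D^2R$ in absolute value. Moving the $D$ components in turn gives (3).
\end{proof}

We write $Z_j = \int_{\K} \Delta_j\, dg$, and for positive weights we let $\E_j$ denote expectation with respect to the probability measure $\Delta_j\, dg / Z_j$. Thus $\E_D$ is the Haar average, $Z_D = 1$, and $Z_0 = \Vol(\comp{b})$.

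%
\section{Gallery volumes}
%
\label{sec:volumes}

In Section~\ref{sec:volumes-main}, we state our two main results, one for Schubert structure constants and one for volumes. In Section~\ref{sec:volumes-schubert}, we realize each Schubert structure constant as the volume of a tree in which most weights are zero. In Section~\ref{sec:volumes-adjacent}, we show that the adjacent coefficients control the effect of making all weights positive, and we deduce the first result from the second.

\subsection{Main result}
\label{sec:volumes-main}

Permutations are given in one-line notation, and running times count bit operations. Recall $c(w)$ from Eq.~\eqref{e:product} and $c^*(w)$ from Definition~\ref{def:adjacent}.

\begin{theorem}
  There is a randomized algorithm with the following property. Given $u_1,\ldots,u_m,w \in S_n$, a rational number $0 < \varepsilon < 1$ and an integer $K \geq 1$, it runs in time polynomial in $m$, $n$, $K$ and $1/\varepsilon$, and with probability at least $3/4$ its output $\hat{c}$ satisfies one of
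  \begin{enumerate}
  \item $|\hat{c} - c(w)| \leq \varepsilon\, c(w)$;
  \item $\hat{c} = 0$ and $c(w) < c^*(w)/K$.
  \end{enumerate}
  \label{thm:main}
\end{theorem}

Taking $K = \lceil 1/\varepsilon \rceil$ gives a single bound that holds for all inputs.

\begin{corollary}
  In time polynomial in $m$, $n$ and $1/\varepsilon$, one can compute a number $\hat{c}$ that satisfies, with probability at least $3/4$,
  \begin{equation}
    |\hat{c} - c(w)| \ \leq\ \varepsilon\, c^*(w) \ \leq\ \varepsilon \max_{w'} c(w') .
  \end{equation}
  \label{cor:additive}
\end{corollary}

Taking the median of independent runs makes the probability of failure exponentially small. The algorithm rests on the following result, whose proof occupies Sections~\ref{sec:transport} and~\ref{sec:sampling}.

\begin{theorem}
  There is a randomized algorithm with the following property. Given a gallery tree of size $D$, weights with $0 \leq b'_r \leq b_r$ and $1 \leq b_r \leq R$ for all $r$, and a rational number $0 < \varepsilon < 1$, it runs in time polynomial in $n$, $D$, $R$ and $1/\varepsilon$. With probability at least $3/4$, it outputs $\Vol(\comp{b})$ with relative error at most $\varepsilon$ and $\Vol(\comp{b}')/\Vol(\comp{b})$ with absolute error at most $\varepsilon$.
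  \label{thm:volume}
\end{theorem}

\subsection{Schubert trees}
\label{sec:volumes-schubert}

We may assume $\ell(w) = \ell(u_1) + \cdots + \ell(u_m)$, since otherwise $c(w) = 0$. Set $u_0 = w_0 w$, so that $c(w) = \int_{\Fl} \schubert_{u_0} \cdots \schubert_{u_m}$.

\begin{definition}
  A \emph{Schubert tree} for $u_0,\ldots,u_m$ consists of a \emph{trunk} and $m+1$ \emph{branches}. The trunk is a path from the root spelling a reduced word for $w_0$. For $0 \leq a \leq m$, the $a$th branch is a path from the end of the trunk spelling a reduced word for $u_a^{-1} w_0$.
  \label{def:schubert-tree}
\end{definition}

The lengths of the $u_a$ sum to $N$, so the tree has size $D = (m+1)N$. Let $F$ be the flag at the end of the trunk, and let $E^a$ be the flag at the end of the $a$th branch. Define nef classes on $X$ by
\[ \alpha = \omega_1 + \cdots + \omega_D , \qquad \eta = \rho(E^0) + \cdots + \rho(E^m) . \]
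The trunk contains every letter, so every proper nonzero subspace of $E^a$ is one of the $V_r$. Hence $\eta = \sum_r e_r \omega_r$ for explicit weights $\comp{e}$ with $0 \leq e_r \leq m+1$.

Let $\phi : X \rightarrow \Fl^{m+1}$ record the flags $E^a$. Let $C_{a,i}$ be the class of the curve in $\Fl^{m+1}$ on which only the subspace of dimension $i$ in the $a$th flag varies.

\begin{lemma}
  We have $\Vol(\comp{e}) = c(w)$. Moreover,
  \begin{equation}
    \rho(F) \cdot \phi^* C_{a,n-i} = \int_{\Fl} \rho(F)\, \schubert_{s_i u_a} \prod_{a' \neq a} \schubert_{u_{a'}}
    \label{e:curve}
  \end{equation}
  if $\ell(s_i u_a) < \ell(u_a)$, and this intersection number is zero otherwise.
  \label{lem:degree}
\end{lemma}

\begin{proof}
  Let $J_a$ be the variety of pairs $(F,E)$ with $F \in X_{w_0 u_a}(E)$. It is a fiber bundle over the first coordinate. The gallery variety maps birationally onto the fiber product of the $J_a$ over $F$, whose class is the product of the pullbacks of the classes of the $J_a$. Thus a condition on $E^a$ contributes the class of the cycle swept out by $F$, and these contributions multiply.

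  Fixing $E^a$ contributes $[X_{w_0 u_a}(E^a)] = \schubert_{u_a}$, so $\phi$ has degree $c(w)$. The sum of the $m+1$ classes $\rho$ on $\Fl^{m+1}$ has top power $D!$, which gives $\Vol(\comp{e}) = c(w)$. Letting the subspace of dimension $n-i$ in $E^a$ vary prepends the letter $n-i$ to a reduced word for $w_0 u_a$. Since $s_{n-i} w_0 u_a = w_0 s_i u_a$, this contributes $\schubert_{s_i u_a}$ if $\ell(s_i u_a) < \ell(u_a)$, and zero otherwise.
\end{proof}

\subsection{Adjacent terms}
\label{sec:volumes-adjacent}

Theorem~\ref{thm:volume} requires positive weights, so we replace $\eta$ by $\alpha + s\eta$ for a large integer $s$. The next two lemmas bound the first order effect of this change.

\begin{lemma}
  We have $\rho(F) \cdot \eta^{D-1} \leq n^5 D!\, c^*(w)$.
  \label{lem:center}
\end{lemma}

\begin{proof}
  The classes $C_{a,i}$ are dual to the nef classes $\varpi_i(E^a)$. Therefore $\eta^{D-1}$ is a nonnegative combination of the $\phi^* C_{a,i}$ with coefficients summing to $D!$. It suffices to bound the right side of Eq.~\eqref{e:curve} by $n^5 c^*(w)$. Let $P = \schubert_{u_1} \cdots \schubert_{u_m}$.

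  For $a=0$, we have $s_i u_0 = w_0 y$ with $y = s_{n-i} w$, so the integral is the coefficient of $\schubert_y$ in $\rho(F) P$. By Eq.~\eqref{e:monk}, it is a sum of at most $N$ terms $(q-p)\, c(y t_{p,q})$. Each $y t_{p,q}$ is adjacent to $w$, so the sum is at most $n^3 c^*(w)$.

  For $a \geq 1$, let $P'$ be obtained from $P$ by replacing $\schubert_{u_a}$ with $\schubert_{s_i u_a}$. By Eq.~\eqref{e:monk}, the integral is a sum of at most $N$ terms $(q-p) [\schubert_y] P'$ with $y = w t_{p,q} \in S_n$. By Proposition~\ref{prop:derivative} and the Leibniz rule, $\sum_{j} \partial P/\partial x_j$ is a positive integer combination of products of Schubert polynomials, one of which is $P'$. Applying Proposition~\ref{prop:derivative} to the right side of Eq.~\eqref{e:product} now gives
  \[ [\schubert_y] P' \ \leq\ [\schubert_y] \sum_{j} \frac{\partial P}{\partial x_j} \ =\ \sum_{\ell(s_k y) > \ell(y)} k\, c(s_k y) . \]
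  For $k>n$, the permutation $s_k y$ has a descent at $k$, so $c(s_k y) = 0$. Each $s_k y$ is adjacent to $w$. Hence $[\schubert_y] P' \leq n^2 c^*(w)$, and the integral is at most $n^5 c^*(w)$.
\end{proof}

\begin{lemma}
  We have $\alpha \cdot \eta^{D-1} \leq 2 D n^6 D!\, c^*(w)$.
  \label{lem:ample}
\end{lemma}

\begin{proof}
  Let $B_r$ be the divisor on which $F^r = F^{\bar{r}}$, and let $i = i_r$. This divisor is the zero locus of the natural map $F^r_i/F^r_{i-1} \rightarrow F^{\bar{r}}_{i+1}/F^{\bar{r}}_i$. Hence for every $\lambda \in \mathbb{Z}^n$,
  \[ \lambda(F^r) = (s_i \lambda)(F^{\bar{r}}) + (\lambda_i - \lambda_{i+1}) B_r . \]

  Consider the trunk or one of the branches, with first flag $F'$ and last flag $F''$, and let $r$ be one of its vertices other than the first. Iterating the relation above gives permutations $y,y'$ such that
  \[ \rho(F'') = (y\rho)(F') + \sum_s \beta_s B_s , \qquad \omega_r = (y' \varpi_{i_r})(F') + \sum_s \beta'_s B_s , \]
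  with both sums over the steps of the path. The word of the path is reduced, so each $\beta_s$ is the pairing of $\rho$ with a positive root, and $\beta_s \geq 1$. Each $\beta'_s$ is either zero or the pairing of $\varpi_{i_r}$ with a root, so $\beta'_s \leq 1$. Consecutive entries of $y' \varpi_{i_r} - y\rho$ differ by at most $n$.

  The class $\eta^{D-1}$ is nonnegative on effective divisors and on nef classes. Therefore
  \[ \omega_r \cdot \eta^{D-1} \leq n\, \rho(F') \cdot \eta^{D-1} + \rho(F'') \cdot \eta^{D-1} . \]
  For the trunk, $F'$ is constant and $F'' = F$. For a branch, $F' = F$ and $F'' = E^a$. In both cases the right side is at most $n\, \rho(F) \cdot \eta^{D-1} + \eta^D$. By Lemmas~\ref{lem:degree} and~\ref{lem:center}, this is at most $2 n^6 D!\, c^*(w)$. Summing over $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Build a Schubert tree, and set
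  \[ s = 2 D^2 n^6 K, \qquad \comp{b}' = s\comp{e}, \qquad \comp{b} = s\comp{e} + (1,\ldots,1), \qquad Q = \frac{\Vol(\comp{b}')}{\Vol(\comp{b})} . \]
  By Lemma~\ref{lem:degree}, $c(w) = Q \Vol(\comp{b})/s^D$. Apply Theorem~\ref{thm:volume} with $R = 1 + (m+1)s$ and error $\varepsilon/100$ to obtain estimates $\hat{V}$ of $\Vol(\comp{b})$ and $\hat{Q}$ of $Q$. Output $\hat{Q}\hat{V}/s^D$ if $\hat{Q} \geq 1/4$, and output $0$ otherwise. The running time is as claimed. Assume both estimates are accurate.

  If $\hat{Q} \geq 1/4$, then $Q \geq 0.24$, so $\hat{Q}$ has relative error at most $\varepsilon/24$ and (1) holds. If $\hat{Q} < 1/4$ and $c(w) = 0$, then again (1) holds.

  Suppose $\hat{Q} < 1/4$ and $c(w) > 0$. Since $\alpha$ is ample and $\eta$ is nef with $\eta^D > 0$, the numbers $\mu_k = \alpha^k \eta^{D-k}$ are positive. They are log-concave by the Khovanskii--Teissier inequalities \cite[Section~1.6]{Laz04}. Thus $\mu_k \leq \mu_0 \tau^k$ for $\tau = \mu_1/\mu_0$, and so
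  \[ \Vol(\comp{b}) = \frac{(\alpha + s\eta)^D}{D!} \leq c(w) (s + \tau)^D , \qquad Q \geq e^{-D\tau/s} . \]
  If $c^*(w) \leq K c(w)$, then Lemma~\ref{lem:ample} gives $\tau \leq 2Dn^6K = s/D$, so $Q \geq 1/e$. This contradicts $Q < 0.26$. Hence (2) holds.
\end{proof}

%
\section{Gallery transport}
%
\label{sec:transport}

For this section and the next, fix a gallery tree and weights with $1 \leq b_r \leq R$. By Lemma~\ref{lem:bounds}, the measures defining $\E_j$ and $\E_{j+1}$ differ by a polynomial factor, but multiplying these factors over all $j$ loses an exponential. We need instead a comparison whose errors add. In Section~\ref{sec:transport-heights}, we state two theorems of Arakelov geometry and bound the height of a gallery variety. In Section~\ref{sec:transport-inequality}, we derive the comparison.

\subsection{Heights}
\label{sec:transport-heights}

We regard $X$ as a scheme over $\mathbb{Z}[\ii]$. The two complex embeddings of this ring are conjugate, so a Hermitian line bundle on $X$ may carry an arbitrary smooth metric over the complex manifold $X(\mathbb{C})$ of one fixed embedding. The arithmetic intersection number of $D+1$ Hermitian line bundles is symmetric and multilinear. We write tensor products additively, and we normalize intersection numbers and heights by the degree of the number field.

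The pullback of $\mathcal{O}(1)$ with the Fubini--Study metric is \emph{nef}, and its height function is the Weil height formed with the Euclidean norm at the infinite places. Sums of nef Hermitian line bundles are nef, and intersection numbers of nef ones are nonnegative \cite[Section~2]{Mor00}.

For a smooth real function $\varphi$ on $X(\mathbb{C})$, let $\overline{\mathcal{O}}(\varphi)$ be the trivial bundle with $\|1\| = e^{-\varphi}$. Its Chern form is $\frac{\ii}{\pi} \partial \overline{\partial} \varphi$, and
\begin{equation}
  \overline{\mathcal{O}}(\varphi) \cdot \overline{M}_1 \cdots \overline{M}_D = \int_{X(\mathbb{C})} \varphi\, c_1(\overline{M}_1) \wedge \cdots \wedge c_1(\overline{M}_D) .
  \label{e:vertical}
\end{equation}

The first result we quote is the arithmetic Hodge index theorem. It extends work of Faltings, Hriljac and Moriwaki \cite{Mor96}, and we use the version in \cite[Theorem~1.3]{YZ17}.

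\begin{theorem}[\cite{YZ17}]
  Let $\overline{L}$ be a nef Hermitian line bundle on $X$ that is ample on the generic fiber. If $\overline{M}$ is a Hermitian line bundle with $\int c_1(\overline{M}) \wedge c_1(\overline{L})^{D-1} = 0$, then $\overline{M}^2 \cdot \overline{L}^{D-1} \leq 0$.
  \label{thm:hodge}
\end{theorem}

The second is Zhang's inequality for the essential minimum \cite[Theorem~5.2]{Zha95}.

\begin{theorem}[\cite{Zha95}]
  Let $\overline{L}$ be as in Theorem~\ref{thm:hodge}. If the algebraic points of $X$ of $\overline{L}$-height at most $H$ are Zariski dense, then $\overline{L}^{D+1} \leq (D+1) H \int c_1(\overline{L})^D$.
  \label{thm:zhang}
\end{theorem}

From now on, let $\overline{L} = \sum_r b_r \overline{L}_r$. It is nef and ample, and its Chern form is $\omega$.

\begin{lemma}
  We have $\overline{L}^{D+1} \leq 2 D^3 R \int \omega^D$.
  \label{lem:height}
\end{lemma}

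\begin{proof}
  For $z \in \mathbb{A}^D$, set $\gamma_0 = 1$ and $\gamma_r = \gamma_{\bar{r}} (1 + z_r f_{i_r})$. The flags $\gamma_r F^0$ give a point of $X$. At each step of the tower, these points fill all but one point of the fiber. Hence those for which every $z_r$ is a root of unity are Zariski dense.

  At such a point, the Pl{\"u}cker vector of $V_r$ is the wedge of the first $i_r$ columns of $\gamma_r$. Its coordinates are algebraic integers. Under every complex embedding, each factor $1 + z f_i$ has operator norm at most $2$ on every exterior power, so the vector has norm at most $2^D$. Thus the $\overline{L}_r$-height of the point is at most $D$, and its $\overline{L}$-height is at most $D^2 R$. Apply Theorem~\ref{thm:zhang}.
\end{proof}

\subsection{The transport inequality}
\label{sec:transport-inequality}

\begin{theorem}
  For every invariant $C^1$ function $\varphi : \K \rightarrow \mathbb{R}$ and $0 \leq j < D$,
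  \begin{equation}
    \big( \E_j \varphi - \E_{j+1} \varphi \big)^2 \ \leq\ 8 D^6 R^2\ \E_j \|\nabla \varphi\|^2 .
    \label{e:transport}
  \end{equation}
  \label{thm:transport}
\end{theorem}

\begin{proof}
  We begin with $j=0$. By Lemma~\ref{lem:coframe}, the map from $\K$ to $X$ is a submersion, so $\varphi$ is a $C^1$ function on $X$. By approximation, we may assume it is smooth. Define positive integers
  \[ d_0 = \int \omega^D = D!\, Z_0 , \qquad d_1 = \int \omega_1 \wedge \omega^{D-1} = (D-1)!\, Z_1 , \]
  and let $\overline{M} = d_0 \overline{L}_1 - d_1 \overline{L}$. Then $\int c_1(\overline{M}) \wedge \omega^{D-1} = 0$, and by Lemma~\ref{lem:density},
  \[ \int \varphi\, c_1(\overline{M}) \wedge \omega^{D-1} = d_0 d_1 (\E_1 \varphi - \E_0 \varphi) . \]
  Set $\mathcal{D} = \frac{\ii}{\pi} \int \partial \varphi \wedge \overline{\partial} \varphi \wedge \omega^{D-1} \geq 0$. Theorem~\ref{thm:hodge} applies to $\overline{M} + \overline{\mathcal{O}}(\lambda \varphi)$ for every real $\lambda$. Expanding with Eq.~\eqref{e:vertical} and integrating by parts gives
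  \[ \overline{M}^2 \cdot \overline{L}^{D-1} + 2 \lambda\, d_0 d_1 (\E_1 \varphi - \E_0 \varphi) - \lambda^2 \mathcal{D} \ \leq\ 0 . \]
  As this holds for all $\lambda$, we conclude that
  \begin{equation}
    d_0^2 d_1^2 (\E_1 \varphi - \E_0 \varphi)^2 \ \leq\ \big( {-\overline{M}^2 \cdot \overline{L}^{D-1}} \big)\, \mathcal{D} .
    \label{e:discriminant}
  \end{equation}

  We bound the two factors on the right. The bundles $\overline{L}_1$, $\overline{L}$ and $\overline{L} - \overline{L}_1$ are nef. With Lemma~\ref{lem:height}, this gives
  \[ -\overline{M}^2 \cdot \overline{L}^{D-1} \ \leq\ 2 d_0 d_1\, \overline{L}_1 \cdot \overline{L}^D \ \leq\ 2 d_0 d_1\, \overline{L}^{D+1} \ \leq\ 4 D^3 R\, d_0^2 d_1 . \]
  Write $\partial \varphi = \sum_r \varphi_r \theta_r$. The value of $d\varphi$ on the vector with coordinates $\xi$ is $2 \operatorname{Re} \sum_r \varphi_r \xi_r$, so Lemma~\ref{lem:coframe} gives $\sum_r |\varphi_r|^2 \leq D \|\nabla \varphi\|^2$. By Lemma~\ref{lem:bounds}(1), we then have $\frac{\ii}{2\pi} \partial \varphi \wedge \overline{\partial} \varphi \leq D \|\nabla \varphi\|^2\, \omega$ as Hermitian forms. Hence
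  \[ \mathcal{D} \ \leq\ 2 D\, d_0\, \E_0 \|\nabla \varphi\|^2 . \]
  Finally, $d_0/d_1 \leq D^2 R$ by Lemma~\ref{lem:bounds}(2). Substituting these three bounds into Eq.~\eqref{e:discriminant} proves Eq.~\eqref{e:transport} for $j=0$.

  For general $j$, contract the vertices $0,\ldots,j$ to the root, obtaining a gallery tree of size $D-j$. By Eq.~\eqref{e:recursion}, its Gram matrix is the submatrix of $G$ on the indices greater than $j$. In particular, $\Delta_j$ and $\Delta_{j+1}$ do not depend on $g_1,\ldots,g_j$. For fixed $g_1,\ldots,g_j$, the function $\varphi$ of the remaining components is invariant for the contracted tree. Apply the case already proved to this function, and then average over $g_1,\ldots,g_j$ using Jensen's inequality.
\end{proof}

%
\section{Gallery sampling}
%
\label{sec:sampling}

We now prove Theorem~\ref{thm:volume} by simulated tempering \cite{MP92}, learning the normalizing constants one level at a time as in \cite{GLR18}. In Section~\ref{sec:sampling-walk}, we define the walk. In Section~\ref{sec:sampling-mixing}, we deduce from Theorem~\ref{thm:transport} a weak Poincar{\'e} inequality in the sense of \cite{RW01}, and from it a rate of convergence. In Section~\ref{sec:sampling-algorithm}, we assemble the algorithm. Each occurrence of $\poly$ denotes an absolute polynomial in $D$ and $R$.

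\subsection{The tempered walk}
\label{sec:sampling-walk}

Let $\delta = 1/(4D^3R)$. Define a function on $\SU(2)$ by
\[ v(h) = \max\big( 0,\ \tfrac{1}{2} \tr h - 1 + \tfrac{1}{4} \delta^2 \big) , \]
and let $q$ be the probability density proportional to $v^4$. It is $C^1$ and is unchanged by inversion and by conjugation. An element at distance $t$ from the identity has trace $2\cos t$. Hence $v$ vanishes outside the ball of radius $\delta$, satisfies $v \leq \delta^2/4$ and $\|\nabla v\| \leq \delta$ where it is positive, and satisfies $v \geq \delta^2/8$ on the ball of radius $\delta/2$. It follows that
\begin{equation}
  \int_{q>0} \frac{\|\nabla q\|^2}{q} = 16\, \frac{\int v^2 \|\nabla v\|^2}{\int v^4} = O(\delta^{-2}) .
  \label{e:fisher}
\end{equation}
It also follows that $q$ can be sampled by rejection from Haar measure, each attempt succeeding with probability at least a constant times $\delta^3$.

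Let $h \in \K$ have independent components with density $q$, and write $\E_h$ for the average over $h$. For a bounded measurable function $\psi$ on $\K$, set $S\psi(g) = \E_h \psi(gh)$.

\begin{lemma}
  If $g$ and $g'$ have the same image in $X$, then the images of $gh$ and $g'h$ have the same distribution. In particular, $S$ preserves invariance. Moreover, $S\psi$ is $C^1$, and
  \[ \|\nabla S\psi(g)\|^2 \leq \poly \cdot\ \E_h \big( \psi(gh) - \psi(g) \big)^2 . \]
  \label{lem:smoothing}
\end{lemma}

\begin{proof}
  We have $k'_r = k_r \tau_r$ for diagonal unitary matrices $\tau_r$, and so $g'_r = \tau_{\bar{r}}^{-1} g_r \tau_r$. Set $h'_r = \tau_r^{-1} h_r \tau_r$. Then $h'$ has the same distribution as $h$, and $g'_r h'_r = \tau_{\bar{r}}^{-1} g_r h_r \tau_r$. Thus $g'h'$ has the same image as $gh$.

  Let $\tilde{q}$ be the density of $h$. Then $S\psi(g) = \int \psi(y)\, \tilde{q}(g^{-1}y)\, dy$ is $C^1$. Since $\tilde{q}$ has total mass $1$,
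  \[ \nabla S\psi(g) = \int \big( \psi(y) - \psi(g) \big)\, \nabla_g \tilde{q}(g^{-1}y)\, dy . \]
  The bound follows from the Cauchy--Schwarz inequality, because $\int \|\nabla \tilde{q}\|^2/\tilde{q}$ is $D$ times the quantity in Eq.~\eqref{e:fisher}.
\end{proof}

Fix $0 \leq j \leq D$, and suppose we know numbers $W_l$ with $Z_l/2 \leq W_l \leq 2 Z_l$ for $j \leq l \leq D$. Let $\sigma$ be the probability measure on $\{j,\ldots,D\} \times \K$ with density proportional to $\Delta_l(g)/W_l$. We call $l$ the \emph{level}. Each level has probability at least $1/(8D)$, and conditional expectation on level $l$ is $\E_l$.

\begin{definition}
  The \emph{tempered walk} stays at $(l,g)$ with probability $1/2$. Otherwise it makes one of the following moves, chosen uniformly.
  \begin{enumerate}
  \item Draw $h$, and move to $(l,gh)$ with probability $\min(1, \Delta_l(gh)/\Delta_l(g))$.
  \item Choose $l' = l \pm 1$ uniformly. If $j \leq l' \leq D$, then move to $(l',g)$ with probability $\min\big(1, \Delta_{l'}(g) W_l / (\Delta_l(g) W_{l'})\big)$.
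  \item If $l = D$, then replace $g$ by a new Haar random element of $\K$.
  \end{enumerate}
  \label{def:walk}
\end{definition}

Each move is reversible with respect to $\sigma$. The transition operator $T$ is therefore self-adjoint on $L^2(\sigma)$, and its spectrum lies in $[0,1]$ because the walk stays put half the time. Write $f_l$ for the restriction of a function $f$ to level $l$, and call $f$ \emph{invariant} if every $f_l$ is. By Lemmas~\ref{lem:density} and~\ref{lem:smoothing}, $T$ preserves invariance.

\subsection{Mixing}
\label{sec:sampling-mixing}

Let $\Dir(f) = \langle f, (1-T)f \rangle_\sigma$. This is half the mean square change in $f$ over one step of the stationary walk.

\begin{lemma}
  Every invariant measurable function $f$ with values in $[0,1]$ satisfies
  \[ \Var_\sigma(f) \leq \poly \cdot \sqrt{\Dir(f)} . \]
  \label{lem:poincare}
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:bounds}(2), for every nonnegative function $\psi$ we have
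  \begin{equation}
    \E_{l+1} \psi \leq DR\ \E_l \psi .
    \label{e:dominate}
  \end{equation}
  Each of the three moves gives a lower bound on $\Dir(f)$. The first is accepted with probability at least $1/e$ by Lemma~\ref{lem:bounds}(3). The stationary flow of the second between $(l,g)$ and $(l+1,g)$ is $1/12$ of the smaller of their two densities, which we bound below using Eq.~\eqref{e:dominate}. Since each level has probability at least $1/(8D)$, we obtain
  \begin{equation}
    \E_l \E_h \big( f_l(gh) - f_l(g) \big)^2 , \quad \E_{l+1} (f_l - f_{l+1})^2 , \quad \E_D (f_D - \E_D f_D)^2 \quad \leq\ \poly \cdot\, \Dir(f) .
    \label{e:moves}
  \end{equation}

  Set $\psi_l = |f_l - \E_D f_D|$. These functions are invariant, the first two bounds in Eq.~\eqref{e:moves} hold with $\psi$ in place of $f$ on the left, and the third gives $\E_D \psi_D \leq \poly \cdot \sqrt{\Dir(f)}$. For $j \leq l < D$, write
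  \begin{multline*}
    \E_l \psi_l - \E_{l+1} \psi_{l+1} = \E_l (\psi_l - S\psi_l) + \big( \E_l S\psi_l - \E_{l+1} S\psi_l \big) \\
    + \E_{l+1} (S\psi_l - \psi_l) + \E_{l+1} (\psi_l - \psi_{l+1}) .
  \end{multline*}
  Each of the four terms is at most $\poly \cdot \sqrt{\Dir(f)}$. For the first and fourth, this follows from Eq.~\eqref{e:moves} and the Cauchy--Schwarz inequality. For the third, use Eq.~\eqref{e:dominate} as well. For the second, apply Theorem~\ref{thm:transport} to $S\psi_l$, then Lemma~\ref{lem:smoothing}, and then Eq.~\eqref{e:moves}.

  Summing over the levels gives $\E_l \psi_l \leq \poly \cdot \sqrt{\Dir(f)}$ for all $l$. Since $0 \leq \psi_l \leq 1$, we have $\Var_\sigma(f) \leq \max_l \E_l \psi_l^2 \leq \max_l \E_l \psi_l$.
\end{proof}

\begin{theorem}
  Start the tempered walk on level $D$ at a Haar random element of $\K$. For every invariant measurable function $f$ with values in $[0,1]$, the expected value of $f$ after $t \geq 1$ steps differs from $\int f\, d\sigma$ by at most $\poly / \sqrt{t}$.
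  \label{thm:mixing}
\end{theorem}

\begin{proof}
  Let $C$ be the polynomial in Lemma~\ref{lem:poincare}, and let $v_t = \Var_\sigma(T^t f)$. The function $T^t f$ is invariant with values in $[0,1]$. Since $1 - T^2 \geq 1 - T$ as operators,
  \[ v_t - v_{t+1} \geq \Dir(T^t f) \geq v_t^2/C^2 . \]
  Hence $1/v_{t+1} \geq 1/v_t + 1/C^2$ whenever $v_{t+1} > 0$, and so $v_t \leq C^2/t$. The starting distribution has density at most $8D$ with respect to $\sigma$. By the Cauchy--Schwarz inequality, the difference in question is at most $\sqrt{8D v_t}$.
\end{proof}

\subsection{Estimating volumes}
\label{sec:sampling-algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
  Suppose $W_j,\ldots,W_D$ are known and $\Phi : \K \rightarrow [0,1]$ is an invariant function that we can evaluate. Let $f$ equal $\Phi$ on level $j$ and zero elsewhere, and let $f'$ be the indicator function of level $j$. Then
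  \[ \E_j \Phi = \int f\, d\sigma \Big/ \int f'\, d\sigma , \]
  and the denominator is at least $1/(8D)$. By Theorem~\ref{thm:mixing} and Chebyshev's inequality, averaging over independent runs of the walk estimates $\E_j \Phi$ with absolute error at most $\varepsilon'$ and failure probability at most $1/(20D)$, using a number of steps polynomial in $D$, $R$ and $1/\varepsilon'$.

  Begin with $W_D = Z_D = 1$. For $j = D,\ldots,1$, use
  \[ Z_{j-1} = Z_j\, \E_j \big( \Delta_{j-1}/\Delta_j \big) . \]
  By Lemma~\ref{lem:bounds}(2), the function on the right takes values in $[1,DR]$. We can therefore estimate its expectation with relative error at most $\varepsilon/(4D)$, and we let $W_{j-1}$ be $W_j$ times this estimate. Provided no estimate fails, every $W_l$ is within a factor $1 \pm \varepsilon/2$ of $Z_l$, as the next stage requires. In particular, $W_0$ is the desired estimate of $\Vol(\comp{b})$.

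  Next take $\Phi = \det G_{\comp{b}'} / \det G_{\comp{b}}$. Since $0 \leq G_{\comp{b}'} \leq G_{\comp{b}}$, it takes values in $[0,1]$. By Lemma~\ref{lem:density}, it is invariant and $\E_0 \Phi = \Vol(\comp{b}')/\Vol(\comp{b})$. Estimate this with absolute error at most $\varepsilon/2$. The probability that any of the $D+1$ estimates fails is at most $1/10$.

  It remains to account for finite precision. A Haar random element of $\SU(2)$ is obtained by normalizing a uniform point of the shell $1/2 \leq |y| \leq 1$ in $\mathbb{R}^4$, drawn by rejection from a cube. Stopping every rejection loop after polynomially many attempts changes the outcome with probability at most $1/20$. Each Gram matrix is computed from Eq.~\eqref{e:recursion} with polynomially many arithmetic operations. Every state of the walk is a product of polynomially many unitary samples, and every minor by which we divide is at least $1$. So, for a fixed sequence of branches, each computed quantity is a Lipschitz function of the random inputs with constant at most exponential in a polynomial. Apart from discrete choices, each branch either tests membership in the shell or compares such a quantity with a fresh uniform random number. Consequently, rounding to polynomially many bits changes some branch with probability at most $1/20$, and otherwise adds an error of at most $\varepsilon/2$. The total probability of failure is less than $1/4$.
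\end{proof}

%
\section{Gallery applications}
%
\label{sec:applications}

Theorem~\ref{thm:main} gives a relative approximation of $c(w)$ whenever $c^*(w)/c(w)$ is polynomially bounded. In Section~\ref{sec:applications-typical}, we show that this is the typical situation in every product. In Section~\ref{sec:applications-schur}, we specialize to Schur polynomials and key polynomials, and we describe what remains open.

\subsection{Typical terms}
\label{sec:applications-typical}

The largest coefficient of any product satisfies $c^*(w) = c(w)$, so Theorem~\ref{thm:main} applies to it with $K=1$. A polynomial value of $K$ covers almost all terms, counted with multiplicity.

\begin{corollary}
  Suppose every term of Eq.~\eqref{e:product} lies in $S_n$, and let $0 < \gamma < 1$. There is a set $\mathcal{W} \subseteq S_n$ with
  \[ \sum_{w \in \mathcal{W}} c(w) \ \geq\ (1-\gamma) \sum_{w \in S_n} c(w) \]
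  such that, for every $w \in \mathcal{W}$, the algorithm of Theorem~\ref{thm:main} approximates $c(w)$ with relative error $\varepsilon$ in time polynomial in $m$, $n$, $1/\varepsilon$ and $1/\gamma$.
  \label{cor:typical}
\end{corollary}

\begin{proof}
  Each $w \in S_n$ is adjacent to at most $n^3$ elements of $S_n$. Since adjacency is symmetric, $\sum_{w \in S_n} c^*(w) \leq n^3 \sum_{w \in S_n} c(w)$. Let $K = \lceil n^3/\gamma \rceil$, and let $\mathcal{W}$ be the set of $w \in S_n$ with $c^*(w) \leq K c(w)$. The coefficients outside $\mathcal{W}$ sum to at most $\sum_{w \in S_n} c^*(w)/K \leq \gamma \sum_{w \in S_n} c(w)$.
\end{proof}

\subsection{Schur and key polynomials}
\label{sec:applications-schur}

For Littlewood--Richardson coefficients, adjacency has a simple description.

\begin{corollary}
  Given partitions $\lambda$, $\mu$ and $\nu$ with $|\nu| = |\lambda| + |\mu|$, one can approximate $c_{\lambda,\mu}^{\nu}$ in randomized time polynomial in $|\nu|$ and $1/\varepsilon$, with error at most $\varepsilon \max_{\nu'} c_{\lambda,\mu}^{\nu'}$. Here $\nu'$ ranges over the partitions obtained from $\nu$ by moving at most one cell.
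  \label{cor:lr}
\end{corollary}

\begin{proof}
  Let $k = |\nu|$. Schur polynomials in $k$ variables are the Schubert polynomials of the permutations with no descent other than $k$, and those for $\lambda$, $\mu$ and $\nu$ lie in $S_{2k}$. Such a permutation $w$ is determined by the set $\{w(1),\ldots,w(k)\}$, and its length is the sum of this set minus a constant. Passing to $s_i w t_{p,q}$ replaces at most one element of the set and then changes at most one element by $\pm 1$. If the sum is preserved, then the first replacement also changes an element by at most $1$. Thus the partition changes by moving at most one cell. Apply Corollary~\ref{cor:additive}.
\end{proof}

The Schubert polynomial of a vexillary permutation is the key polynomial of its Lehmer code \cite{LS82,Mac91}. This gives the following statement for the products singled out in \cite{AQ19}.

\begin{corollary}
  Consider any product of vexillary key polynomials and Schur polynomials $s_\lambda(x_1,\ldots,x_k)$, where $k$ may vary from factor to factor. Each coefficient in its Schubert expansion can be approximated to within $\varepsilon$ times the largest adjacent coefficient, in randomized time polynomial in the degree, the number of factors, the number of variables and $1/\varepsilon$.
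\end{corollary}

Theorem~\ref{thm:main} does not give a relative approximation of every coefficient, because the ratio $c^*(w)/c(w)$ can be exponentially large.

\begin{example}
  Let $k \geq 3$ and $\mu = (k,k-1,\ldots,1)$, and consider the product of the one-row Schur polynomials $s_{(\mu_a)}(x_1,\ldots,x_k)$ for $1 \leq a \leq k$. Its coefficients are Kostka numbers, and the coefficient of $s_\mu$ is $1$. Moving the last cell to the first row gives the adjacent partition $\nu = (k+1,k-1,\ldots,2,0)$. Since $\nu$ has distinct parts, Kostant's multiplicity formula for the coefficient of $s_\nu$ has only one nonzero term. That term counts the ways to write the highest root as a sum of positive roots, and so it equals $2^{k-2}$.
  \label{ex:kostka}
\end{example}

For the permanent, Jerrum, Sinclair and Vigoda \cite{JSV04} removed the corresponding ratio from the running time by assigning learned weights to the near-perfect matchings. The natural analog here is to allow weights $\comp{b}$ of exponential size, adapted to the given permutations. Theorem~\ref{thm:transport} depends polynomially on the largest weight and does not cover that case. Whether every Schubert structure constant can be approximated with small relative error in polynomial time remains open.

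\end{document}
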